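\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}

\begin{document}

\title{Curvature of the limit shape for a class of\\
heavy-tailed last passage percolation models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study directed last passage percolation on $\Z^d$, $d\ge2$, with i.i.d.\
nonnegative weights whose tail is $t^{-d}(\log t)^{-\beta+o(1)}$ for some
$\beta>d$. The rest of the weight distribution is arbitrary. We prove that the
shape function is twice continuously differentiable in the open orthant, and
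that the limit shape has nonvanishing principal curvatures in every interior
direction. To our knowledge this is the first verification of the curvature
hypothesis for an i.i.d.\ lattice model that is not exactly solvable, and the
first for any i.i.d.\ lattice model with $d\ge3$. The proof separates the large
weights from the small ones and shows that their accumulated effect is to run
the affine normal flow on the dual of the limit shape.

\medskip
\noindent{\it Key words}: Last passage percolation, limit shape, curvature,
heavy tails, affine normal flow.

\medskip
\noindent{\it AMS 2020 subject classifications.} Primary 60K35; secondary
60G55, 53E10, 35K96.
\end{abstract}

\section{Introduction and main results}\label{sec1}

Over the last three decades the geometry of limit shapes has become a central
theme in the study of random growth. Much of the theory of fluctuations and of
infinite geodesics rests on the \emph{curvature hypothesis}, which says that the
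limit shape separates quadratically from its tangent planes. It goes back to
\cite{Newman,NP}, and its verification for lattice models is a long-standing
open problem; see \cite{ADH} for a survey.

In this paper we consider \emph{directed last passage percolation} in dimension
$d\ge2$. Let $(\omega_v)_{v\in\Z^d}$ be independent copies of a random variable
$\omega\ge0$. A directed path increases one coordinate by $1$ at each step, and
its weight is the sum of $\omega_v$ over its vertices, the first one excluded.
For $v\le v'$ let $T(v,v')$ be the largest weight of a directed path from $v$ to
$v'$, and put $T(v)=T(0,v)$. A maximising path is called a geodesic. The
\emph{shape function} is
\[
g(x)=\lim_{n\to\infty}n^{-1}T(\lfloor nx\rfloor),\qquad x\in\R_+^d,
\]
and the limit shape is the set $\{g\le1\}$.

Martin \cite{Martin} showed that $g$ is finite, concave and continuous when
$\int_0^\infty\P(\omega>t)^{1/d}dt<\infty$. Curvature is known when there is a
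formula for $g$. This is the case for exponential and geometric weights in
$d=2$, and for continuum models whose symmetries determine the shape
\cite{Ham,HN}. On the other hand, a large atom at the top of the support creates
a flat edge \cite{DL}. First order regularity has seen major progress recently.
The preprint \cite{OAI} proves strict convexity and differentiability for planar
first passage percolation with exponential weights, and \cite{JRS} proves
differentiability of $g$ for $d=2$ and general weights under moment assumptions.
In continuous space differentiability has been obtained from shear invariance;
see \cite{BE} and the work of Bakhtin and Dow cited there. These results do not
give two-sided bounds on second derivatives. Our aim is to prove such bounds, in
every dimension, under the following condition.

\medskip
\noindent\textbf{Assumption (A):} For some $\beta>d$,
\[
\P(\omega>t)=t^{-d}(\log t)^{-\beta+o(1)}\qquad\text{as }t\to\infty .
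\]

Assumption (A) implies Martin's condition, so passage times grow linearly.

\begin{theo}[Curvature]\label{th1}
Let $d\ge2$ and let (A) hold.
\begin{itemize}
\item[(i)] There is $\vartheta=\vartheta(d,\beta)\in(0,1)$ such that
$g\in C^{2,\vartheta}_{\rm loc}((0,\infty)^d)$.
\item[(ii)] For all $x\in(0,\infty)^d$ and $z\in\R^d\setminus\R x$ we have
$z\cdot D^2g(x)z<0$.
\end{itemize}
\end{theo}

The line $\R x$ has to be excluded in (ii) because $g$ is homogeneous. Theorem
\ref{th1} is derived from a description of what the large weights do to the
shape. Let $g_k$ be the shape function of the weights
$\omega_v1_{\{\omega_v\le e^k\}}$, and let
\[
Q_k=\{y\in\R^d:\ y\cdot x\ge g_k(x)\text{ for all }x\in\R_+^d\}.
\]
Under the \emph{affine normal flow} the boundary of a convex body moves inwards
with normal speed equal to its Gauss curvature to the power $1/(d+1)$. Following
\cite{LT}, we exhaust the interior of $Q_k$ by an increasing sequence of smooth
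convex bodies $P^j$ of positive curvature. Let $P^j_s$ be the body at time $s$
of the flow (empty after extinction), and set
\begin{equation}\label{defh}
h^k_s(x)=\inf_j\ \inf_{y\in P^j_s}y\cdot x,\qquad x\in\R^d,\ s\ge0.
\end{equation}
Thus $h_0^k=g_k$ on $\R^d_+$. Throughout the paper we write
\[
\kappa=\frac{2d}{d+1},\qquad \bar\beta=\frac{2\beta}{d+1}>\frac43 .
\]

\begin{theo}[Approximation by the flow]\label{th2}
Let (A) hold. There is $\eta=\eta(d)\in(0,1)$ with the following property. For
every $a>0$ there are times $\tau_k=k^{1-\bar\beta+o(1)}$ such that, on any
compact subset of $(0,\infty)^d$ and for all large $k$,
\[
h^k_{(1-k^{-\eta})\tau_k}-k^{-a}\ \le\ g\ \le\ h^k_{(1+k^{-\eta})\tau_k}+k^{-a}.
\]
\end{theo}

Section \ref{sec2} explains the method informally, and Section \ref{sec3}
discusses the scope of the results. Section \ref{sec4} collects the tools.
Theorem \ref{th1} is deduced from Theorem \ref{th2} in Section \ref{sec5}, and
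Section \ref{sec6} contains the proof of Theorem \ref{th2}.

\section{Basic ideas and methodology}\label{sec2}

This section is heuristic and is not used in the proofs.

\subsection{One scale of large weights}

Our approach resembles the treatment of L\'evy driven moving averages by
Basse-O'Connor, Lachi\`eze-Rey and Podolskij \cite{BLP}. They isolate the big
jumps of the noise as a sparse Poisson system, discard or average out the
remaining noise, and compute the response of a nonlinear statistic to a big jump
from a local approximation of the kernel. We use none of their theorems, but we
share their separation of large values from small ones. Large weights play the part of big jumps, and the shape
function of the smaller weights plays the part of the kernel.

Suppose that we add weights $W\gg e^k$, at a small density $\lambda$, to the
model with shape function $g_k$. Between two large weights the passage time is
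close to its mean, hence to $g_k$. Relative to a linear function $q\in Q_k$, a
displacement $z$ therefore costs $N(z)=q\cdot z-g_k(z)$, and each large weight
earns $W$. The function $q$ ceases to dominate the shape function when a path
can earn more than it pays. As in the Flory argument \cite{BBP}, this happens
when $\lambda W^d\vol\{N\le1\}$ exceeds a threshold. By the symmetries of the
Poisson process, the threshold depends on the body $\{N\le1\}$ only up to linear
maps.

If $\partial Q_k$ is smooth with Gauss curvature $\mathcal K$, and $q$ lies at a
small depth $s$, then $\{N\le1\}$ is close to an ellipsoid passing through the
origin, of volume proportional to $\mathcal K^{1/2}s^{-(d+1)/2}$. All such
ellipsoids are linearly equivalent. So the boundary of $Q_k$ recedes by
\[
s\approx{\rm const}\cdot(\lambda W^d)^{2/(d+1)}\,\mathcal K^{1/(d+1)},
\]
with the same constant in all directions. This is one step of the affine normal
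flow. That monotone, affine invariant schemes lead to this flow is a known
principle \cite{AGLM,BS}, and Calder and Smart \cite{CS} established it for the
convex hull peeling of random points.

\subsection{Accumulation of scales}

Under (A) the weights of order $e^j$ contribute a time $j^{-\bar\beta}$. All
weights above $e^k$ together contribute $k^{1-\bar\beta}$, which is $k$ times
more than any one of these scales. Two things follow. First, the flow has time
to smooth out the unknown function $g_k$. Second, we can afford to delete a
small fraction of the scales, and this creates the gaps between small and large
weights that were assumed above.

In this way $g$ is approximated at every small scale by a smooth, curved
function, with a relative error that is a power of the scale. The errors are
summable over dyadic scales, so the second derivatives converge and cannot
degenerate. This last step is modelled on Caffarelli's perturbation method
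\cite{Caf}.

\section{Some remarks and applications}\label{sec3}

\subsection{General comments}

Assumption (A) concerns only the far tail. The law may have atoms or gaps, and
by adding a constant one can allow weights that are merely bounded below. The
tail is nevertheless essential to the proof. We obtain nothing for light tails.
Nor do we treat tails $t^{-\alpha}$ with $\alpha>d$, for which a single scale
contributes as much as all the larger ones. The curvature problem remains open
in those cases. Consequences of curvature whose proofs also need exponential
moments do not follow from Theorem \ref{th1}.

Last passage percolation with tail index below $d$ was analysed in \cite{HM}.
The multi-scale structure at the critical index was studied by Ganguly, Ginsburg
and Nam \cite{GGN}, whose work is closest to ours in its setting; see also
\cite{BSV} for estimates of the shape function up to constants. These papers
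concern the size of passage times. For $d=2$, \cite{GGN} obtains a lower bound
$n(\log n)^{3/4}/\log\log n$ when $\beta=0$, and superlinear growth when
$1<\beta<3/2$. These two numbers agree with our $1/\kappa$ and with the value of
$\beta$ at which $\bar\beta=1$.

\subsection{Two consequences}

Let $\Sigma=\{x\in\R_+^d:\sum_ix_i=1\}$, and let $S$ be a compact subset of its
relative interior. Theorem \ref{th1}, Taylor's formula and concavity give a
constant $K_S$ such that
\[
K_S^{-1}\|z-x\|^2\le\nabla g(x)\cdot z-g(z)\le K_S\|z-x\|^2,
\qquad x\in S,\ z\in\Sigma .
\]
This is the two-sided curvature hypothesis in its usual form.

Next, a mixture of a bounded law with an arbitrarily small proportion of a law
satisfying (A) again satisfies (A). Hence, in every dimension, the laws whose
limit shape is $C^2$ and curved in all interior directions are dense in total
variation among all laws on $[0,\infty)$.

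\section{Preliminaries}\label{sec4}

We write $|x|=\sum_i|x_i|$, $\|x\|$ for the Euclidean norm, and
$\one=(1,\dots,1)$. The letters $K$ and $c$ stand for large and small positive
constants, not always the same ones, that depend only on $d$ and the law of
$\omega$. Sequences $v_i$, $z_i$ have increments $\Delta v_i=v_i-v_{i-1}$,
$\Delta z_i=z_i-z_{i-1}$.

For nonnegative i.i.d.\ weights with
$I(\omega):=\int_0^\infty\P(\omega>t)^{1/d}dt<\infty$ we use the following facts
from \cite[Proposition 2.1, Theorem 2.3, Lemma 3.5]{Martin}. The limit defining
$g$ exists in $L^1$. The function $g$ is concave, positively homogeneous and
continuous on $\R^d_+$, and
\begin{equation}\label{martin}
\E T(v)\le g(v),\qquad g(x)\le K(d)\,I(\omega)|x|.
\end{equation}
Both $T$ and $g$ are nondecreasing in each coordinate. Rounding $v$ up to a grid
of mesh $\eps L$ and letting $\eps\to0$, we find that
\begin{equation}\label{shape}
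q\cdot x\ge g(x)\text{ on }\R_+^d\quad\Longrightarrow\quad
\E\max_{|v|\le L}\big(T(v)-q\cdot v\big)=o(L).
\end{equation}
We denote by $T[f]$ and $g[f]$ the passage time and shape function of the
weights $f(\omega_v)$. They are monotone and sublinear in $f$. By \eqref{martin}
there is $K_0$ with $g[f](x)\le K_0|x|$ whenever $0\le f(w)\le2w$.

The next inequality is a version of convex concentration, in the spirit of
\cite{Maurey}.

\begin{lem}\label{expm}
For bounded $f\ge0$ we have $\log\E e^{T[f](v)}\le\E T[e^f-1](v)$.
\end{lem}

\begin{proof}
Write $T[f](v)=Z(a_1,\dots,a_m)$, where the $a_j$ are the weights involved. As a
function of one variable $a\ge0$, $Z$ equals a constant plus $(a-r)_+$ for some
$r\in[0,\infty]$. Since $e^a-e^{a-r}\ge r$ for $a\ge r$,
\[
\log\E e^{(a_j-r)_+}\le\E\big[e^{(a_j-r)_+}-1\big]\le\E(e^{a_j}-1-r)_+ .
\]
Let $b_j$ be independent copies of $e^{a_j}-1$, and let $Z_j$ be the mean of
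$Z(b_1,\dots,b_j,a_{j+1},\dots,a_m)$ over $b_1,\dots,b_j$. The map
$X\mapsto\log\E e^X$ is convex, so the display gives
$\log\E_{a_{j+1}}e^{Z_j}\le Z_{j+1}$. Hence $\E e^{Z_0}\le e^{Z_m}$.
\end{proof}

We need the following classical facts about the affine normal flow
\cite{Andrews,Chow,ST}. A smooth convex body $P$ of positive curvature stays
smooth and positively curved until it shrinks to a point. The flow preserves
inclusion. An invertible affine map with linear part $\Lambda$ takes solutions
to solutions, time being multiplied by $|\det\Lambda|^{2/(d+1)}$. In particular,
an ellipsoid of volume $V$ shrinks homothetically to its centre in time
$c(d)V^{2/(d+1)}$. We also use John's theorem: a convex body contains an
ellipsoid whose $d$-fold dilation about its centre contains the body.

\begin{lem}\label{flow}
There is $\gamma=\gamma(d)\in(0,1)$ such that $h_s=h_s^k$ has the following
properties, with constants independent of $k$.
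\begin{itemize}
\item[(i)] $h_s$ is concave, homogeneous, upper semicontinuous and nondecreasing
in $s$. It equals $-\infty$ outside $\R^d_+$ and $g_k$ on $\partial\R_+^d$, and
$g_k\le h_s\le g_k+Ks^{1/\kappa}|\cdot|$ on $\R^d_+$.
\item[(ii)] For $x\in(0,\infty)^d$ we have
$\vol\{y\in Q_k:y\cdot x\le h_s(x)\}\ge c\,s^{(d+1)/2}$.
\item[(iii)] Let $x\in(0,\infty)^d$ and $0<\tau\le1$. Then $p=\nabla h_\tau(x)$
exists, and there is a linear map $A:\R^{d-1}\times\R\to\R^d$ with
\[
|\det A|=1,\qquad A(0,1)\in\R_+x,\qquad
\|A\|\le K\tau^{-d/2}\big(|x|/\min_ix_i\big)^{d-1},
\]
such that, whenever $\|u\|^2+|s|<c\tau$,
\begin{equation}\label{taylor}
\Big|h_{\tau+s}(A(u,1))-p\cdot A(u,1)-s+\tfrac12\|u\|^2\Big|
\le K\tau^{-\gamma}\big(\|u\|^2+|s|\big)^{1+\gamma}.
\end{equation}
\end{itemize}
\end{lem}

This is a scale invariant form of the interior estimates of Loftin and Tsui
\cite{LT}. We prove it in Subsection \ref{pfflow}.

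\section{Proof of Theorem \ref{th1}}\label{sec5}

We use Theorem \ref{th2} with $a=(d+2)\bar\beta$. Fix a compact subset $S$ of
the relative interior of $\Sigma$, let $x\in S$, and put
$\mathbb H=\{z:\sum_iz_i=0\}$. In this section constants may depend on $S$.

\medskip
\noindent\emph{Step (i): Approximation at one scale.}
For small $r>0$ let $k=\lceil r^{-2/(\bar\beta-1+\eta/2)}\rceil$, so that
$r^2/\tau_k=k^{-\eta/2+o(1)}$. Take $A$ and $p$ from Lemma \ref{flow}(iii) with
$\tau=\tau_k$. By \eqref{taylor}, $h_\tau(A(u,1))$ is finite for
$\|u\|^2<c\tau$, so these points lie in $\R^d_+$. Applying this to $\pm u$ gives
\begin{equation}\label{tilt}
|A(u,0)_i|\le K\tau^{-1/2}\|u\|\,A(0,1)_i,\qquad i=1,\dots,d.
\end{equation}
In particular, for $\|u\|\le2r$ the direction of $A(u,1)$ stays in a fixed
compact subset of $(0,\infty)^d$. Theorem \ref{th2}, homogeneity, \eqref{taylor}
and the bound on $\|A\|$ now give
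\[
\big|g(A(u,1))-p\cdot A(u,1)+\tfrac12\|u\|^2\big|\le r^2k^{-\gamma\eta/2+o(1)},
\qquad\|u\|\le2r .
\]
Let $l$ be the linear function for which $\tilde A(u,t):=A(u,t-l(u))$ maps
$\R^{d-1}\times\{0\}$ onto $\mathbb H$. By \eqref{tilt},
$|l(u)|\le k^{-\eta/4+o(1)}$ for $\|u\|\le r$. By homogeneity the last display
therefore holds for $\tilde A$ and $\|u\|\le r\le r_0$ with the bound
$r^{2+\vartheta}$, for some $\vartheta=\vartheta(d,\beta)\in(0,1)$ and $r_0>0$.

Write $\tilde A(0,1)=x/\mu$. Define a quadratic form on $\mathbb H$ by
$\mathcal A_r(\mu\tilde A(u,0))=\mu\|u\|^2$, and set $a_r=\mu r^2$ and
$\mathcal W_r=\{\mathcal A_r\le a_r\}$. We have shown that
\begin{equation}\label{quad}
\big|g(x+z)-p\cdot(x+z)+\tfrac12\mathcal A_r(z)\big|\le a_rr^\vartheta,
\qquad z\in\mathcal W_r .
\end{equation}
Since $|\det\tilde A|=1$, the $(d-1)$-dimensional volume of $\mathcal W_r$ is
\begin{equation}\label{volW}
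\vol\mathcal W_r=c(d)\mu^dr^{d-1}=c(d)\,a_r^d\,r^{-d-1}.
\end{equation}

\noindent\emph{Step (ii): Comparison of neighbouring scales.}
Extend $g$ by $-\infty$ outside $\R^d_+$. The function
$\Phi(z)=2g(x)-g(x+z)-g(x-z)$ is convex on $\mathbb H$ and vanishes at $0$. By
\eqref{quad}, $|\Phi-\mathcal A_r|\le4a_rr^\vartheta$ on $\mathcal W_r$. Hence,
if $r_0$ is small,
\[
\tfrac12\mathcal W_r\subset\{\Phi\le a_r/2\}\subset\mathcal W_r .
\]
Let $r,r'\le r_0$ differ by a factor of at most $2$, labelled so that
$\lambda=a_{r'}/a_r\ge1$. Convexity of $\Phi$ gives
$\frac12\mathcal W_r\subset\mathcal W_{r'}\subset2\lambda\mathcal W_r$. By
\eqref{volW}, $2^{-d-1}\lambda^d\le(2\lambda)^{d-1}$, that is, $\lambda\le4^d$.
Both quadratic forms are thus within $Ka_rr^\vartheta$ of $\Phi$ on
$\frac12\mathcal W_r$. By homogeneity,
\[
|\mathcal A_{r'}-\mathcal A_r|\le Kr^\vartheta\mathcal A_r
\qquad\text{on }\mathbb H .
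\]

\noindent\emph{Step (iii): Conclusion.}
Fix $r_0$ so small that $Kr_0^\vartheta\le1/2$ in the last bound. Along
$r=2^{-j}r_0$ the forms $\mathcal A_r$ stay comparable to $\mathcal A_{r_0}$ and
converge to a form $\mathcal A$. At the scale $r_0$ the map $\tilde A$ and its
inverse are bounded uniformly in $x\in S$. Therefore
\[
c\|z\|^2\le\mathcal A_r(z),\ \mathcal A(z)\le K\|z\|^2,
\]
and \eqref{volW} gives $cr^2\le a_r\le Kr^2$. Now \eqref{quad} says that on every
small ball of $\Sigma$ with centre in $S$ and radius $r$, the function $g$ is
within $Kr^{2+\vartheta}$ of a polynomial of degree two. By Campanato's
characterisation of H\"older spaces \cite{Camp}, $g|_\Sigma$ is locally
$C^{2,\vartheta}$ in the interior of $S$. Since
$\Phi(z)=\mathcal A(z)+o(\|z\|^2)$, its Hessian at $x$ is $-\mathcal A$. As $S$
was arbitrary and $g$ is homogeneous, both assertions follow. \qed

\section{Proof of Theorem \ref{th2}}\label{sec6}

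\subsection{Notation and outline of the proof}

Fix a large integer $M\ge2$. From now on $k$ is large, $h_s=h^k_s$, and
\[
\delta=\gamma/200,\qquad b=(\log k)^2,\qquad\zeta=e^{-b/4},\qquad
\tau_*=k^{1/2-\bar\beta}.
\]
Note that $b=k^{o(1)}$, while $\zeta$ is smaller than every power of $k$. To
stay away from $\partial\R^d_+$ we use the linear map
$Jx=x+\zeta(\sum_ix_i)\one$, which has $\det J\ge1$.

The intervals $(e^{k+(j-1)b},e^{k+jb}]$, $1\le j\le k^M$, are called
\emph{bands}. Let $n$ be an integer with $2\le n\le k^\delta$. Given
$i\in\{1,\dots,n\}$, delete the bands with $j\equiv i\pmod n$. The bands with
$j<i$ form the \emph{initial part}. The other maximal unions of consecutive
remaining bands are called \emph{blocks}. A block has the form $(e^y,e^{y'}]$
with $k+b\le y\le k^{M+1}$ and $b\le y'-y\le nb$, and the band below it has been
deleted.

With a block we associate the finite measure $\nu$ on $(e^y,e^{y'}]$ given by
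\[
\P\big(\omega1_{\{e^y<\omega\le e^{y'}\}}\le t\big)=e^{-\nu(t,\infty)},
\qquad t\ge0,
\]
and a Poisson process $\Pi$ of marked points $(z,w)$, $z\in\R^d$, with intensity
$dz\,\nu(dw)$. The largest marks in the cells $v+[0,1)^d$ (zero for an empty
cell) have the same joint law as the weights $\omega_v1_{\{e^y<\omega_v\le
e^{y'}\}}$. We write $|\nu|$ for the mass of $\nu$, and
$I_\nu=\int_0^\infty\nu(t,\infty)^{1/d}dt$.

For a convex body $E\subset\R^d$ let $G(E,L)$ be the maximum of $\sum_jw_j$ over
all chains of distinct points $(z_j,w_j)\in\Pi$ such that, with $z_0=0$,
\[
\Delta z_j\in s_jE\quad\text{for some }s_j>0\text{ with }\sum_js_j\le L .
\]
This is a continuous greedy path model, cf.\ \cite{GM}. By convexity of $E$, a
subchain of an admissible chain is admissible. Put
$\Gamma(E)=\limsup_{L\to\infty}\E G(E,L)/L$. Volume preserving linear maps
preserve the law of $\Pi$, and $G(rE,L)=G(E,rL)$. Hence
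\begin{equation}\label{equiv}
\Gamma(DE)=|\det D|^{1/d}\,\Gamma(E)
\end{equation}
for every invertible linear map $D$. For $|\rho|\le1/4$ we set
\[
E_\rho=\{(u,t)\in\R^{d-1}\times\R:\ 2t^2+\|u\|^2\le2t+\rho\},
\qquad\Gamma_\rho=\Gamma(E_\rho).
\]
These ellipsoids increase with $\rho$ and lie in the ball $B(0,2)$. For $\rho>0$
they contain $B(0,\rho/4)$.

The main estimate says that adding a block advances the flow by a time close to
$\Gamma_0^\kappa$. Inequalities between functions are understood on $\R^d_+$.

\begin{prop}\label{step}
Let $(e^y,e^{y'}]$ be a block, $\lambda\in[1,2]$ and
$\xi(w)=\lambda w1_{\{e^y<w\le e^{y'}\}}$. Let
$0\le f(w)\le2w1_{\{w\le e^{y-b}\}}$, $\rho\in[1/k,1/4]$ and $\eps\ge0$. There
is $c_1=c_1(d)>0$ such that the following holds if
$0<s\le c_1\rho^{3/\gamma}\tau$ and $\tau+s\le1$.
\begin{itemize}
\item[(i)] If $g[f]\le h_\tau\circ J+\eps|\cdot|$ and
$s^{1/\kappa}>(1+\rho)\lambda\Gamma_\rho$, then
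\[g[f+\xi]\le h_{\tau+s}\circ J+(\eps+K\zeta)|\cdot|.\]
\item[(ii)] If $g[f]\ge h_\tau-\eps|\cdot|$ and
$s^{1/\kappa}<(1-\rho)\lambda\Gamma_{-\rho}$, then
\[g[f+\xi]\ge h_{\tau+s}-(\eps+K\zeta)|\cdot|.\]
\end{itemize}
\end{prop}

The initial part has no gap below it. For it a rough bound is enough.

\begin{prop}\label{init}
Let $f_*(w)=w1_{\{w\le e^k\}}+2w1_{\{e^k<w\le e^{k+nb}\}}$. Then
$g[f_*]\le h_{\tau_*}\circ J+K\zeta|\cdot|$.
\end{prop}

The two propositions are proved in Subsections \ref{pfstep} and \ref{pfinit}.

\subsection{Preliminary estimates}

The first lemma allows us to replace the small weights by their shape function.
Part (ii) uses a simple form of Alexander's convex hull argument \cite{Alex}.

\begin{lem}\label{small}
Let $0\le f(w)\le\min(2w,W)$ with $W\ge1/\zeta$, and put
$\ell=W\zeta^{-2}\log W$.
\begin{itemize}
\item[(i)] There is an a.s.\ finite $\Xi$ such that, for all $m$ and all lattice
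points $0=v_0\le\dots\le v_m$,
\[
\sum_{j=1}^mT[f](v_{j-1},v_j)\le\sum_{j=1}^m\E T[f](\Delta v_j)
+K\zeta(|v_m|+m\ell)+\Xi .
\]
\item[(ii)] $\E T[f](\lfloor x\rfloor)\ge g[f](x)-K\zeta|x|-K\ell$ for all
$x\in\R^d_+$.
\end{itemize}
\end{lem}

\begin{proof}
Write $\mu(v)=\E T[f](v)$ and $U=W/\zeta$. Since $U(e^{f/U}-1)\le(1+\zeta)f$,
Lemma \ref{expm} gives $\E e^{T[f](v)/U}\le e^{(\mu(v)+K_0\zeta|v|)/U}$.
Moreover, $\sum_{v\ge0}e^{-\zeta|v|/U}\le(2W^3)^d$ and $e^{\zeta\ell/U}=W$. Let
$\Xi$ be the supremum over all chains of
\[
\sum_j\Big(T[f](v_{j-1},v_j)-\mu(\Delta v_j)-(K_0+1)\zeta|\Delta v_j|
-K\zeta\ell\Big).
\]
For a fixed chain the terms are independent. Summing exponential moments over
all chains gives $\E e^{\Xi/U}\le\sum_m2^{-m}$ if $K$ is large. This proves (i).

Let $\hat\mu(x)$ be the maximum of $\sum_v\lambda_v\mu(v)$ subject to
$\lambda_v\ge0$ and $\sum_v\lambda_vv\le x$, where $v\in\Z^d_+$ and
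$0<|v|\le\lceil\ell\rceil$. Cut a geodesic to $\lfloor Lx\rfloor$ into pieces of
length $\lceil\ell\rceil$, apply (i), and let $L\to\infty$. This gives
$g[f](x)\le\hat\mu(x)+K\zeta|x|$. The linear program has $d$ constraints, so it
has a maximiser with at most $d$ nonzero $\lambda_v$. Round these down. Since
$\mu$ is superadditive and nondecreasing,
$\mu(\lfloor x\rfloor)\ge\hat\mu(x)-dK_0\lceil\ell\rceil$.
\end{proof}

\begin{lem}\label{greedy}
For every block and $0<\rho\le1/4$ we have
\begin{itemize}
\item[(i)] $c\,e^y|\nu|^{1/d}\le\Gamma_{-1/4}\le\Gamma_{1/4}\le KI_\nu$;
\item[(ii)] $\limsup_{L\to\infty}G(DE_\rho,L)/L\le\Gamma(DE_\rho)$ a.s., for
every invertible $D$;
\item[(iii)] $\Gamma_\rho\le\Gamma_{-\rho}+K\rho^{1/8}I_\nu$.
\end{itemize}
\end{lem}

\begin{proof}
(i) The set of $(z_1,\dots,z_m)$ with $\sum\|\Delta z_j\|\le2L$ has volume at
most $(KL/m)^{dm}$. For a Poisson process of intensity $\lambda$, the
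probability that some polygon of length at most $2L$ from the origin visits $m$
points is therefore at most $(K\lambda^{1/d}L/m)^{dm}$. Hence
\begin{equation}\label{count}
\E[\text{maximal number of points visited}]\le K\lambda^{1/d}L .
\end{equation}
Taking $\lambda=\nu(t,\infty)$ and integrating over $t$ gives the upper bound.
For the lower bound note that $\|u\|\le t$ implies $(u,t)\in2tE_{-1/4}$. From the
current point $z$, always move to the point of $\Pi$ in $z+\{\|u\|\le t\}$ with
the smallest last coordinate. The costs $2t$ of these steps are i.i.d.\ with
mean $K|\nu|^{-1/d}$, and each step earns at least $e^y$.

(ii) Removing a point changes $G$ only if the point belongs to a given optimal
chain, and then by at most its mark. The Poincar\'e inequality for Poisson
functionals \cite{LP} thus gives ${\rm var}\,G\le e^{y'}\E G=O(L)$. Apply the
Borel--Cantelli lemma along $L=j^2$ and use monotonicity in $L$.

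(iii) By (i) we may assume $\rho\le1/9$. From the definition of $E_\rho$,
\begin{equation}\label{fast}
(u,t)\in E_\rho,\quad t\ge\sqrt\rho\quad\Longrightarrow\quad
(u,t)\in(1+3\sqrt\rho)E_{-\rho}.
\end{equation}
Take an optimal chain $z_j=(u_j,t_j)$ for $G(E_\rho,L)$, and let
$F_j=t_j-\sqrt\rho\,(s_1+\dots+s_j)$, $F_0=0$. Call $j<j'$ an inversion if
$F_j>F_{j'}$. Discard each point that forms an inversion with the origin or with
a point whose mark is at least as large as its own. No inversions remain. By
\eqref{fast} the remaining chain is admissible for
$G(E_{-\rho},(1+3\sqrt\rho)L)$.

It remains to bound the discarded marks. Fix $w<e^{y'}$ with
$\lambda=\nu(w,\infty)>0$, and pass to the subchain formed by the origin and the
points with marks above $w$. Call a step of this subchain bad if it lies between
the two points of an inversion of the subchain. Each discarded point with a mark
above $w$ is an endpoint of a bad step. On $E_\rho$ we have
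$\|(u,t)\|^2\le2t+\rho$. Summing over the steps within one inversion, we get
\[
\sum\frac{\|\Delta z_j\|^2}{s_j}\le3\sqrt\rho\sum s_j,\qquad\text{and so}\qquad
\sum\|\Delta z_j\|\le2\rho^{1/4}\sum s_j .
\]
A minimal family of inversions covering all bad steps covers each step at most
twice. So the bad steps have total length at most $4\rho^{1/4}L$.

Put $r=\rho^{1/8}\lambda^{-1/d}$. At most $4\rho^{1/8}\lambda^{1/d}L$ bad steps
are longer than $r$. Apart from the first step, at least half of the steps of
length at most $r$ give disjoint pairs of points within distance $r$ of each
other. The proof of \eqref{count} applies to sequences of disjoint such pairs,
with $K\lambda^2r^d$ in place of $\lambda$. Altogether the expected number of
bad steps is at most $K\rho^{1/8}\lambda^{1/d}L+1$. Integrating over $w$, we find
that the expected discarded total is at most $K\rho^{1/8}I_\nu L+2e^{y'}$.
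Together with (i) this proves (iii).
\end{proof}

\subsection{Proof of Theorem \ref{th2} from the propositions}

We may assume $a>d\bar\beta$. By (A), uniformly over all blocks,
\[
e^y|\nu|^{1/d}\ge k^{-o(1)}y^{-\beta/d},\qquad I_\nu\le nk^{o(1)}y^{-\beta/d}.
\]
Put $\rho_k=k^{-\gamma/10}$. Since $\gamma/80>2\delta$, Lemma \ref{greedy} gives
\begin{equation}\label{gam}
k^{-o(1)}y^{-\bar\beta}\le\Gamma_{-1/4}^\kappa\le\Gamma_0^\kappa
\le n^2k^{o(1)}y^{-\bar\beta},\qquad
\Gamma_{\pm\rho_k}=(1+o(k^{-\delta}))\Gamma_0 .
\end{equation}
Let $\tau^{(i)}$ be the sum of $\Gamma_0^\kappa$ over the blocks belonging to
$i$, and let $\tau(n)=\max_i\tau^{(i)}$. At least $k/(2nb)$ of these blocks have
$y\le2k$. Hence
\begin{equation}\label{tau}
n^{-1}k^{1-\bar\beta-o(1)}\le\tau(n)\le n^2k^{1-\bar\beta+o(1)} .
\end{equation}
In particular, all times used below tend to zero. Also, $\tau\ge\tau_*$ and
$s\le K\Gamma_0^\kappa$ imply $s\le c_1k^{-3/10}\tau=c_1\rho_k^{3/\gamma}\tau$.

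\medskip
\noindent\emph{Step (i): The upper bound.}
Let $\lambda=n/(n-1)$. Let $f_i(w)$ equal $w$ for $w\le e^k$, $\lambda w$ on the
bands that remain for $i$, and zero elsewhere. Then
\[
\frac1n\sum_{i=1}^nf_i(w)=w1_{\{w\le\bar W\}},\qquad\bar W=e^{k+k^Mb}.
\]
By (A), $I(\omega1_{\{\omega>\bar W\}})\le k^{M(1-\beta/d)+o(1)}$. We choose $M$
so that this is at most $k^{-a-2}$. Sublinearity and \eqref{martin} give
$g\le\max_ig[f_i]+k^{-a-1}|\cdot|$.

The part of $f_i$ below the first block is at most $f_*$. Start from Proposition
\ref{init} and add the blocks in increasing order, using Proposition
\ref{step}(i) with $\rho=\rho_k$ and $s=(1+k^{-\delta})(\lambda\Gamma_0)^\kappa$.
This is allowed by \eqref{gam}. There are at most $k^M$ blocks, and
$\tau_*\le\tau(n)/n$. We obtain
\begin{equation}\label{upper}
g\le h_{(1+K/n)\tau(n)}\circ J+2k^{-a-1}|\cdot| .
\end{equation}

\noindent\emph{Step (ii): The lower bound.}
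Choose $i$ with $\tau^{(i)}=\tau(n)$, ignore the initial part, and take
$\lambda=1$. By Lemma \ref{flow}(i), $g_k\ge h_\tau-K\zeta|\cdot|$ with
$\tau=\zeta^\kappa$. Add the first $\lceil k^{3/5}\rceil$ blocks, which have
$y\le2k$, using Proposition \ref{step}(ii) with $\rho=1/4$ and
\[
s=\min\big\{c_14^{-3/\gamma}\tau,\ (\Gamma_{-1/4}/2)^\kappa\big\},
\]
where $\tau$ is the current time. Each step either multiplies $\tau$ by $1+c$ or
adds at least $k^{-\bar\beta-o(1)}$. So $\tau_*$ is reached within
$Kb+k^{1/2+o(1)}<k^{3/5}$ steps. By \eqref{gam} and \eqref{tau}, these first
blocks contribute less than $k^{-\delta}\tau(n)$ to $\tau(n)$. Add the other
blocks with $\rho=\rho_k$ and $s=(1-k^{-\delta})\Gamma_0^\kappa$. By monotonicity
in the weights,
\begin{equation}\label{lower}
g\ge h_{(1-2k^{-\delta})\tau(n)}-k^{-a-1}|\cdot| .
\end{equation}

\noindent\emph{Step (iii): The choice of $\tau_k$.}
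The concave functions $h_s$, $s\le1$, satisfy $0\le h_s\le K|\cdot|$. They are
therefore uniformly Lipschitz on compact subsets of $(0,\infty)^d$, and there
$h_s\circ J=h_s+O(\zeta)$. The inequalities of the theorem follow from
\eqref{upper} and \eqref{lower} with $\tau_k=\tau(\lfloor k^\delta\rfloor)$ and
$\eta=\delta/2$.

To find the order of $\tau_k$, note that \eqref{taylor} with $u=0$ and the bound
on $\|A\|$ give $h_{2\tau}(\one)-h_\tau(\one)\ge c\tau^{1+d/2}$. This exceeds
$k^{-a}$ for $k^{-\bar\beta}\le\tau\le1$. The bounds \eqref{upper} and
\eqref{lower} hold with the same flow for $n=2$ and $n=\lfloor k^\delta\rfloor$.
Comparing them at the point $\one$ yields $c\tau(2)\le\tau_k\le K\tau(2)$.
Finally, $\tau(2)=k^{1-\bar\beta+o(1)}$ by \eqref{tau}. \qed

\subsection{Proof of Proposition \ref{step}}\label{pfstep}

In this subsection we multiply all marks of $\Pi$ by $\lambda$, so that
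$\Gamma(E_{\pm\rho})$ becomes $\lambda\Gamma_{\pm\rho}$. We use Lemma
\ref{small} with $W=2e^{y-b}$. Then $W+(\zeta\rho)^{-1}\le\ell\le\zeta e^y$, so
that
\begin{equation}\label{absorb}
K\ell\le\rho w\qquad\text{for every mark }w .
\end{equation}

\noindent\emph{Step (i): The cost body is almost an ellipsoid.}
Let $x\in(0,\infty)^d$ and $p=\nabla h_{\tau+s}(x)$. The function
$N(z)=p\cdot z-h_\tau(z)$ is sublinear with values in $[0,\infty]$. We claim that
there is a linear map $D$ with
\begin{equation}\label{sand}
|\det D|^{1/d}=s^{-1/\kappa},\qquad DE_{-\rho}\subset\{N\le1\}\subset DE_\rho .
\end{equation}
Take $A$ from Lemma \ref{flow}(iii) at time $\tau+s$, and let
$D(u,t)=A(u/\sqrt s,t/s)$. Put $B=D^{-1}\{N\le1\}$, $R=128/\rho$ and
$N_0(u,t)=t+\|u\|^2/(2t)$. If $c_1$ is small, \eqref{taylor} gives
\[
|N\circ D-N_0|\le K(R^2s/\tau)^\gamma N_0\le\tfrac\rho8N_0
\qquad\text{on the cone }\mathcal C=\{\|u\|\le Rt\}.
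\]
On $E_{-\rho}$ we have $\rho/2\le t\le1$, $\|u\|\le1$ and $N_0\le1-\rho/2$. Hence
$E_{-\rho}\subset B$. On $B\cap\mathcal C$ we have $t\le N_0\le1+\rho/4$, and
hence $B\cap\mathcal C\subset E_\rho$.

Now let $z=(u,t)\in B\setminus\mathcal C$. Choose a unit vector $\hat u$ with
$u=\|u\|\hat u$, and put $\hat z=(\hat u/2,1/2)\in B\cap\mathcal C$. Some point
$(u',t')=(1-\theta)z+\theta\hat z$, $0<\theta<1$, lies in
$B\cap\partial\mathcal C$. It satisfies $\|u'\|^2\le4t'=4\|u'\|/R$, so
$0\le t'\le\|u'\|\le4/R$. As $\|u'\|\ge\theta/2$, we get $\theta\le8/R$, and then
$\|z\|\le32/R=\rho/4$. Thus $z\in E_\rho$, and \eqref{sand} holds.

\medskip
\noindent\emph{Step (ii): Proof of assertion (i).}
Fix $x\in\Sigma$ and apply Step (i) at $Jx$. Since $p\ge0$, $p\cdot Jx\le K$ and
$Jx\ge\zeta\one$, we have $|p|\le K/\zeta$. Let $N_+$ be the gauge of
$E=J^{-1}DE_\rho$. By \eqref{sand}, $N_+(z)\le N(Jz)\le K|z|/\zeta$ for $z\ge0$.
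Also $-E\subset(8/\rho)E$. Therefore $N_+\le K/(\zeta\rho)$ on $[-1,1]^d$.

Couple $\Pi$ with the weights so that $\xi(\omega_v)$ is the largest mark in
$v+[0,1)^d$. Consider a geodesic for $T[f+\xi](v)$. Let $v_1,\dots,v_m$ be its
successive vertices, other than $v_0=0$, with $\xi(\omega_{v_j})>0$. Let
$(z_j,w_j)$ be the corresponding points of $\Pi$, and put $v_{m+1}=v$. Then
\[
T[f+\xi](v)\le\sum_{j=1}^{m+1}T[f](v_{j-1},v_j)+\sum_{j=1}^mw_j .
\]
By hypothesis, $\E T[f](z)\le p\cdot Jz-N_+(z)+\eps|z|$ for $z\in\Z^d_+$. Also,
$N_+(\Delta z_j)\le N_+(\Delta v_j)+K\ell$. So Lemma \ref{small}(i) and
\eqref{absorb} give
\[
T[f+\xi](v)\le p\cdot Jv+(\eps+K\zeta)|v|+\Xi+K\ell
+\sum_{j=1}^m\big((1+\rho)w_j-N_+(\Delta z_j)\big).
\]
The last sum is at most $\sup_{L\ge0}((1+\rho)G(E,L)-L)$. This is a.s.\ finite by
Lemma \ref{greedy}(ii), because \eqref{equiv} gives
$(1+\rho)\Gamma(E)\le(1+\rho)\lambda\Gamma_\rho s^{-1/\kappa}<1$. Take
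$v=\lfloor Lx\rfloor$, divide by $L$, and let $L\to\infty$. Since
$p\cdot Jx=h_{\tau+s}(Jx)$, assertion (i) follows.

\medskip
\noindent\emph{Step (iii): Proof of assertion (ii).}
On $\partial\R^d_+$ we have $h_{\tau+s}=h_\tau\le g[f+\xi]+\eps|\cdot|$. Suppose
that assertion (ii), with a large constant $K_1$ in place of $K$, fails at some
point. That point is then interior. Let $q$ be a supergradient of $g[f+\xi]$
there, so that $q\cdot z\ge g[f+\xi](z)$ on $\R^d_+$. The maximum $\eps'$ of
$h_{\tau+s}(z)-q\cdot z$ over $\Sigma$ exceeds $\eps+K_1\zeta$, and it is
attained at an interior point $x$. Hence $p=q+\eps'\one$ equals
$\nabla h_{\tau+s}(x)$. With $N$ and $D$ from Step (i), the hypothesis gives
\begin{equation}\label{lowg}
g[f](z)\ge q\cdot z+K_1\zeta|z|-N(z),\qquad z\in\R^d_+ .
\end{equation}

This time let $\Pi$ be independent of $(\omega_v)$. Let $\xi_v$ be the largest
mark and $n_v$ the number of points in the cell of $v$. The functions $f$ and
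$\xi$ have disjoint supports, so $\max(f(\omega_v),\xi_v)$ is stochastically
smaller than $(f+\xi)(\omega_v)$. Thus \eqref{shape} holds with $q$ for the
passage time $\tilde T$ of the weights $\max(f(\omega_v),\xi_v)$. Let $T'$ be the
passage time of the weights $\omega'_v=2e^{y'}(n_v-1)_+$. Since
$I(\omega'_v)\le Ke^{y'}|\nu|^{2/d}\le K\zeta$, \eqref{shape} holds for $T'$ with
$K\zeta\one$.

Take an optimal chain $(z_j,w_j)_{j\le m}$ for $G=G(DE_{-\rho},L)$. By
\eqref{sand}, $\Delta z_j\in\R^d_+$ and $\sum N(\Delta z_j)\le L$. The sites
$v_j=\lfloor z_j\rfloor$ satisfy $\Delta v_j\ge\lfloor\Delta z_j\rfloor$ and
$|v_m|=O(L)$. Joining them by geodesics for $f$, we get
\[
\tilde T(v_m)\ge\sum_jT[f](v_{j-1},v_j)+\sum_j(w_j-W)-T'(v_m)-2e^{y'}n_0 .
\]
The last two terms account for cells with several points and for the cell of the
origin. We now condition on $\Pi$. By Lemma \ref{small}(ii) and \eqref{lowg},
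\[
\E\Big[\sum_jT[f](v_{j-1},v_j)\,\Big|\,\Pi\Big]
\ge q\cdot z_m+(K_1-K)\zeta|z_m|-L-Km\ell .
\]
For large $K_1$ the term in $|z_m|$ absorbs $\E T'(v_m)$ up to $o(L)$. Using
\eqref{absorb} and $q\cdot v_m\le q\cdot z_m$, we arrive at
\[
\E\big[\tilde T(v_m)-q\cdot v_m\big]\ge(1-\rho)\E G-L-o(L).
\]
The left side is at most $o(L)$ by \eqref{shape}. But
$\limsup(1-\rho)\E G/L=(1-\rho)\lambda\Gamma_{-\rho}s^{-1/\kappa}>1$, a
contradiction. \qed

\subsection{Proof of Proposition \ref{init}}\label{pfinit}

Write $g_*=g[f_*]$, $w_v=f_*(\omega_v)$, $W_-=e^{k-b}$, $W_+=2e^{k+nb}$ and
$H=(n+2)b$. Then $w_v\le W_+$ and $\log(W_+/W_-)\le H\le k^{\delta+o(1)}$.

\medskip
\noindent\emph{Step (i): Large weights on a geodesic.}
Suppose that $N(z)=q\cdot z-g_*(z)\ge0$ on $\R^d_+$, that $|q|\le W_-$, and that
$\vol\{z\ge0:N(z)\le1\}\le k^{\beta-2d\delta}$. We show that
\begin{equation}\label{gain}
g_*-g_k\le(1+H)N+\zeta|\cdot| .
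\end{equation}
Let $t\in[W_-,W_+]$, $\Theta=2(H+4)$ and $U=\Theta t$. On $v+[0,1)^d$ we have
$N\le N(v)+|q|$. Therefore
\[
\sum_{v\in\Z^d_+}e^{-N(v)/U}\le e\int_{\R^d_+}e^{-N(z)/U}dz
\le KU^dk^{\beta-2d\delta}.
\]
By (A), $\P(w_0>t)\le t^{-d}k^{-\beta+o(1)}$. Hence
$\chi:=e^2\P(w_0>t)\sum_ve^{-N(v)/U}\le1/2$.

Let $\bar w=wU/(w+U)$, which is at most $U$ and at most $U\log(1+w/U)$. By Lemma
\ref{expm} the passage time $\bar T$ of these weights satisfies
$\E e^{(\bar T(v)-q\cdot v)/U}\le e^{-N(v)/U}$. Fix $v$. For a path $\pi$ from
$0$ to $v$, with its first vertex removed, let $m_t(\pi)$ be the number of
vertices with $w>t$. Cut $\pi$ at these vertices and bound $\bar w$ at each of
them by $U$. For fixed cut points, the passage times of the pieces without the
cut points and the weights at the cut points are all independent. Summing over
the cut points gives
\[
\E\max_\pi\exp\Big(m_t(\pi)+\frac1U\Big(\sum_\pi\bar w-q\cdot v\Big)\Big)
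\le\sum_{m\ge0}\chi^m\le2 .
\]
Now let $\pi$ be a geodesic for $T[f_*](v)$, and put $m(t)=\E m_t(\pi)$ for all
$t>0$. The derivative of $w-\bar w$ is at most $\min(1,2w/U)$. By Jensen's
inequality,
\begin{equation}\label{boot}
\Theta t\,m(t)\le\mathcal E+\int_0^{W_+}\min(1,2w/U)\,m(w)\,dw,\qquad
\mathcal E:=q\cdot v-\E T[f_*](v)+\Theta W_+ .
\end{equation}
Put $\varphi(t)=\mathcal E+K_0|v|(W_-/t)^{1/2}$ and
$\alpha=\sup_{t>0}tm(t)/\varphi(t)$. Since $tm(t)\le K_0|v|$, the number $\alpha$
is finite and the ratio is at most $1$ for $t\le W_-$. It vanishes for
$t\ge W_+$. For $t\in[W_-,W_+]$ the right side of \eqref{boot} is at most
$\mathcal E+\alpha(4+H)\varphi(U)$, and $\mathcal E\le\varphi(U)\le\varphi(t)$.
Thus $\alpha\le\max(1,1/\Theta+\alpha/2)$, which forces $\alpha\le1$. It follows
that
\[
\E T[f_*](v)-g_k(v)\le e^km(e^k)+\int_{e^k}^{W_+}m(w)\,dw
\le(1+H)\big(\mathcal E+K_0\zeta^2|v|\big).
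\]
Letting $v\to\infty$ along a ray proves \eqref{gain}.

\medskip
\noindent\emph{Step (ii): Comparison of caps.}
Let $Q_*$ be defined from $g_*$ as $Q_k$ is from $g_k$. Fix $x_0\in\Sigma$ and put
$x=Jx_0$. Choose $r>g_*(x)$ so that the cap $C=\{y\in Q_*:y\cdot x\le r\}$ has
volume $k^{3d\delta-\beta}$. Since $K_0\one+[0,1]^d\subset Q_*\subset\R^d_+$, we
have $r\le K$ and $|y|\le K/\zeta\le W_-$ on $C$. Let $q+E$ be the John ellipsoid
of $C$, with centre $q$. Then $q\cdot z-g_*(z)\ge\max_{y\in E}y\cdot z$. So
$\{N\le1\}$ lies in the polar of $E$, whose volume is at most
$Kk^{\beta-3d\delta}$. Thus Step (i) applies to $q$.

By \eqref{gain} the map
\[
y\mapsto\frac{y+\zeta\one+(1+H)q}{2+H}
\]
sends $Q_k$ into $Q_*$. It therefore sends $\{y\in Q_k:y\cdot x\le r-\zeta|x|\}$
into $C$. This cap of $Q_k$ has volume at most
$(2+H)^d\vol C\le k^{5d\delta-\beta}$, which is less than
$c\tau_*^{(d+1)/2}=ck^{(d+1)/4-\beta}$. By Lemma \ref{flow}(ii),
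$r-\zeta|x|\le h_{\tau_*}(x)$. As $g_*(x_0)\le g_*(x)\le r$, the proof is
complete. \qed

\subsection{Proof of Lemma \ref{flow}}\label{pfflow}

The first sentence of (i) and the bound $h_s\ge g_k$ follow from \eqref{defh}.
Let $y\in Q_k$ and $r\in(0,\infty)^d$ with $\prod_ir_i\ge Ks^{(d+1)/2}$. The
interior of $Q_k$ contains an ellipsoid with centre $y+r$ that survives beyond
time $s$. Hence $h_s(x)\le(y+r)\cdot x$. Optimising over $y$ and $r$ gives the
rest of (i).

We prove (ii) and (iii) for $P=P^j$ with $j$ large, and then let $j\to\infty$.
Until then, $h_s(x)=\min_{y\in P_s}y\cdot x$ and
$C(x,s)=\{y\in P:y\cdot x\le h_s(x)\}$. The constants in Steps (i)--(iv) depend
only on $d$. We write $y=(y',y_d)$.

\medskip
\noindent\emph{Step (i): Volumes of caps.} We claim that, before extinction,
\begin{equation}\label{cap}
c\,s^{(d+1)/2}\le\vol C(x,s)\le Ks^{(d+1)/2}.
\end{equation}
The centre of the John ellipsoid of $C(x,s)$ is not in $P_s$. So this ellipsoid
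vanishes by time $s$, which gives the upper bound. For the lower bound we may
assume, by affine invariance, that
\begin{equation}\label{john}
x=(0,1),\qquad B(0,1)\subset C(x,s)\subset B(0,d),
\end{equation}
and must show that $s\le K$. Here $1\le h_s(0,1)\le d$. By convexity,
$\|y\|\le d\max(1,y_d)$ on $P$. Hence $P$ lies in the open cone
$\{y_d+2d>\|y'\|/d\}$. The hyperboloids
$y_d=(\|y'\|^2+(\kappa s)^{2/\kappa})^{1/2}$ solve the flow and issue from the
cone $y_d=\|y'\|$. By the maximum principle the compact body $P_s$ stays inside
their affine image. So $h_s(0,1)\ge cs^{1/\kappa}-2d$, and $s\le K$.

\medskip
\noindent\emph{Step (ii): Normalisation.}
Apply an affine map that puts $C(x,\tau)$ in the position \eqref{john}. By
\eqref{cap}, the time $\tau$ becomes a time $\tau'\in[c,K]$. For large $j$ the
body has a larger cap $\{y\in P:y_d\le r\}$ whose volume is a prescribed large
constant. This cap contains $B(0,1)$, so it lies in $B(0,K)$. If the constant is
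large enough, the John ellipsoid of the cap still has volume at least $1$ at
time $2\tau'$. Thus $P_{2\tau'}$ contains a ball $B(o,c)$ with $\|o\|\le K$, and
necessarily $o_d\ge1$. After a bounded shear that preserves $y_d$ we have, for
some $r\ge c$,
\[
o=(0,o_d),\qquad B(0,r)\subset P,\qquad B(o,r)\subset P_{2\tau'},\qquad
h_{\tau'}(0,1)\ge1 .
\]
The function $\sigma(u,s)=-h_s(u,1)$ is smooth, and convex in $u\in\R^{d-1}$. In
terms of it the flow reads
\begin{equation}\label{pde}
\sigma_s=-(\det D^2\sigma)^{-1/(d+1)} .
\end{equation}
Let $\Omega=\{(u,s):0\le s\le2\tau',\ \sigma<0\}$. Its closure does not meet
$\{s=0\}$. On $\Omega$ we have $0<-\sigma\le o_d-r\|u\|$, so $\|u\|$ and
$|\sigma|$ are bounded. For $(u,s)\in\Omega$ the cap $C((u,1),s)$ contains half
of $B(0,r)$ and has volume at most $K$. It therefore lies in $B(0,K)$. It
contains the point $y\in P_s$ that minimises $y\cdot(u,1)$, and $D\sigma=-y'$.
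Hence $\|D\sigma\|\le K$ on $\Omega$.

\medskip
\noindent\emph{Step (iii): Second derivatives.}
We use Pogorelov's argument in its parabolic form \cite{GH,LT}. Fix a unit
vector, take it as the first coordinate direction, and consider a maximum point
in $\Omega$ of
\[
\Psi=\log(-\sigma)+\log\sigma_{11}+\tfrac12\sigma_1^2 .
\]
A linear change of $u$ with determinant one that fixes the first basis vector
makes $D^2\sigma$ diagonal at this point. It changes neither \eqref{pde} nor
$\Psi$. Let $(\sigma^{ij})=(D^2\sigma)^{-1}$ and
$\mathcal L=\sum\sigma^{ij}\partial_{ij}+(d+1)\sigma_s^{-1}\partial_s$.
Differentiating the logarithm of \eqref{pde}, we find at this point
\[
\mathcal L\sigma=2d,\qquad\mathcal L\sigma_1=0,\qquad
\mathcal L\sigma_{11}\ge\sum_{i,j}\frac{\sigma_{1ij}^2}{\sigma_{ii}\sigma_{jj}} .
\]
At the maximum we have $\Psi_s\ge0$ and $D^2\Psi\le0$, and
$\sigma_i/\sigma=-\sigma_{11i}/\sigma_{11}$ for $i\ge2$. Since $\sigma_s<0$,
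\[
0\ge\mathcal L\Psi=\frac{2d}\sigma-\sum_i\frac{\sigma_i^2}{\sigma^2\sigma_{ii}}
+\frac{\mathcal L\sigma_{11}}{\sigma_{11}}
-\sum_i\frac{\sigma_{11i}^2}{\sigma_{11}^2\sigma_{ii}}+\sigma_{11}
\ge\frac{2d}\sigma-\frac{\sigma_1^2}{\sigma^2\sigma_{11}}+\sigma_{11}.
\]
So $X=|\sigma|\sigma_{11}$ satisfies $X^2\le2dX+\sigma_1^2$ there. We conclude
that $|\sigma|\,\|D^2\sigma\|\le K$ on $\Omega$.

\medskip
\noindent\emph{Step (iv): The speed.}
Here we follow Tso \cite{Tso}. Let $\psi\ge r$ be the support function of $P_s-o$
on the unit sphere, $s\le2\tau'$. Put $\mathfrak r=\nabla^2\psi+\psi\,{\rm Id}$,
$F=-\psi_s=(\det\mathfrak r)^{-1/(d+1)}$ and $Y=F/(\psi-r/2)$. Then
\[
F_s=\frac F{d+1}\tr\big(\mathfrak r^{-1}(\nabla^2F+F\,{\rm Id})\big).
\]
At a spatial maximum of $Y$ we have
$\nabla^2F+F\,{\rm Id}\le Y(\mathfrak r-\frac r2{\rm Id})$. At such a point,
\[
Y_s\le Y^2\Big(2-\frac{r\tr\mathfrak r^{-1}}{2(d+1)}\Big),\qquad
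\tr\mathfrak r^{-1}\ge F^{\frac{d+1}{d-1}}\ge(rY/2)^{\frac{d+1}{d-1}} .
\]
Thus $Y_s\le-Y^2$ there as soon as $Y\ge K$, and so $\max Y\le K+1/s$. This gives
$|\sigma_s|\le(K+1/s)(o_d+\sigma)\le K$ on $\Omega\cap\{s\ge\tau'/2\}$.

\medskip
\noindent\emph{Step (v): Conclusion.}
We have $\sigma(0,\tau')\le-1$. By the bounds on $D\sigma$ and $\sigma_s$, it
follows that $\sigma\le-1/2$ for $\|u\|,|s-\tau'|\le c$. There Steps (iii), (iv)
and \eqref{pde} give $c\,{\rm Id}\le D^2\sigma\le K\,{\rm Id}$. On this set of
matrices the right side of \eqref{pde} is concave and uniformly elliptic. The
infimum of its tangent planes extends it to all symmetric matrices with the same
properties. Bounded smooth solutions of such equations satisfy interior H\"older
estimates for $D^2\sigma$ and $\sigma_s$ in the parabolic metric, by the theorem
of Krylov \cite{Krylov}; see also \cite{Wang}. So the Taylor expansion of
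$\sigma$ at $(0,\tau')$, of order two in $u$ and one in time, has remainder at
most $K(\|u\|^2+|s-\tau'|)^{1+\gamma}$, with $\gamma=\gamma(d)$.

Choose a bounded, block diagonal linear map $A'$ of $\R^{d-1}\times\R$, with
determinant one and positive last entry, such that $u\mapsto h_{\tau'}(A'(u,1))$
has Hessian $-{\rm Id}$ at $0$. By \eqref{pde} and affine invariance, the time
derivative there is $1$. This is \eqref{taylor} in the normalised coordinates.
Let $\Lambda$ be the linear part of the normalisation in Step (ii), and let
$\theta=|\det\Lambda|^{2/(d+1)}=\tau'/\tau$. In the original coordinates
\eqref{taylor} holds with
\[
A(u,t)=\theta^{-1}\Lambda^{\sf T}A'(\sqrt\theta\,u,t),\qquad|\det A|=1 .
\]

For large $j$, assertion (i) shows that $C(x,\tau)$ lies in
$\{y\ge0:y\cdot x\le K|x|\}$. Hence $\|\Lambda^{-1}\|$ and $|p|$ are at most
$K|x|/\min_ix_i$. The bound on $\|A\|$ follows from
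$\|\Lambda\|\le|\det\Lambda|\,\|\Lambda^{-1}\|^{d-1}$. Finally let $j\to\infty$
along a subsequence on which $A$ and $p$ converge. The support functions decrease
pointwise to \eqref{defh}, so \eqref{taylor} passes to the limit. With
homogeneity it shows that $h_\tau$ is differentiable at $x$ with gradient $p$.
This proves (iii), and the limit in \eqref{cap} gives (ii). \qed

\begin{thebibliography}{99}

\bibitem{Alex} K.S. Alexander (1997). Approximation of subadditive functions and
convergence rates in limiting-shape results. {\em Ann. Probab.} 25, 30--55.

\bibitem{AGLM} L. Alvarez, F. Guichard, P.-L. Lions and J.-M. Morel (1993).
Axioms and fundamental equations of image processing. {\em Arch. Rational Mech.
Anal.} 123, 199--257.

\bibitem{Andrews} B. Andrews (1996). Contraction of convex hypersurfaces by their
affine normal. {\em J. Differential Geom.} 43, 207--230.

\bibitem{ADH} A. Auffinger, M. Damron and J. Hanson (2017). {\em 50 Years of
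First-Passage Percolation}. American Mathematical Society.

\bibitem{BE} Y. Bakhtin and B. Edidin (2026). Differentiability of shape function
for piecewise smooth Lagrangians in Poissonian random environments.
arXiv:2610.29966.

\bibitem{BS} G. Barles and P.E. Souganidis (1991). Convergence of approximation
schemes for fully nonlinear second order equations. {\em Asymptotic Anal.} 4,
271--283.

\bibitem{BSV} J. Baslingker, D. Spivak and B. Vir\'ag (2026). The shape function
of last passage percolation up to constants. arXiv:2611.24319.

\bibitem{BLP} A. Basse-O'Connor, R. Lachi\`eze-Rey and M. Podolskij (2016). Limit
theorems for a class of stationary increments L\'evy driven moving averages.
arXiv preprint.

\bibitem{BBP} G. Biroli, J.-P. Bouchaud and M. Potters (2007). Extreme value
problems in random matrix theory and other disordered systems.
arXiv:cond-mat/0702244.

\bibitem{Caf} L.A. Caffarelli (1990). Interior $W^{2,p}$ estimates for solutions
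of the Monge--Amp\`ere equation. {\em Ann. of Math.} 131, 135--150.

\bibitem{CS} J. Calder and C.K. Smart (2020). The limit shape of convex hull
peeling. {\em Duke Math. J.} 169, 2079--2124.

\bibitem{Camp} S. Campanato (1964). Propriet\`a di una famiglia di spazi
funzionali. {\em Ann. Scuola Norm. Sup. Pisa} 18, 137--160.

\bibitem{Chow} B. Chow (1985). Deforming convex hypersurfaces by the $n$th root of
the Gaussian curvature. {\em J. Differential Geom.} 22, 117--138.

\bibitem{DL} R. Durrett and T.M. Liggett (1981). The shape of the limit set in
Richardson's growth model. {\em Ann. Probab.} 9, 186--193.

\bibitem{GGN} S. Ganguly, V. Ginsburg and K. Nam (2024). Last passage percolation
in hierarchical environments. arXiv:2411.08018.

\bibitem{GM} J.-B. Gou\'er\'e and R. Marchand (2008). Continuous first-passage
percolation and continuous greedy paths model: linear growth. {\em Ann. Appl.
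Probab.} 18, 2300--2319.

\bibitem{GH} C.E. Guti\'errez and Q. Huang (1998). A generalization of a theorem
by Calabi to the parabolic Monge--Amp\`ere equation. {\em Indiana Univ. Math. J.}
47, 1459--1480.

\bibitem{HM} B. Hambly and J.B. Martin (2007). Heavy tails in last-passage
percolation. {\em Probab. Theory Relat. Fields} 137, 227--275.

\bibitem{Ham} J.M. Hammersley (1972). A few seedlings of research. {\em Proc.
Sixth Berkeley Symp. Math. Statist. Probab.}, Vol. 1, 345--394.

\bibitem{HN} C.D. Howard and C.M. Newman (1997). Euclidean models of
first-passage percolation. {\em Probab. Theory Relat. Fields} 108, 153--170.

\bibitem{JRS} C. Janjigian, F. Rassoul-Agha and T. Sepp\"al\"ainen (2026).
Differentiability of the shape function in the planar corner growth model.
arXiv:2611.33433.

\bibitem{Krylov} N.V. Krylov (1982). Boundedly inhomogeneous elliptic and
parabolic equations. {\em Izv. Akad. Nauk SSSR Ser. Mat.} 46, 487--523.

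\bibitem{LP} G. Last and M. Penrose (2018). {\em Lectures on the Poisson
Process}. Cambridge University Press.

\bibitem{LT} J. Loftin and M.-P. Tsui (2008). Ancient solutions of the affine
normal flow. {\em J. Differential Geom.} 78, 113--162.

\bibitem{Martin} J.B. Martin (2004). Limiting shape for directed percolation
models. {\em Ann. Probab.} 32, 2908--2937.

\bibitem{Maurey} B. Maurey (1991). Some deviation inequalities. {\em Geom. Funct.
Anal.} 1, 188--197.

\bibitem{Newman} C.M. Newman (1995). A surface view of first-passage percolation.
{\em Proc. International Congress of Mathematicians (Z\"urich, 1994)},
1017--1023.

\bibitem{NP} C.M. Newman and M.S.T. Piza (1995). Divergence of shape fluctuations
in two dimensions. {\em Ann. Probab.} 23, 977--1005.

\bibitem{OAI} OpenAI (2026). Strict convexity and differentiability of the planar
exponential first-passage limit shape. Preprint, github.com/openai/math.

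\bibitem{ST} G. Sapiro and A. Tannenbaum (1994). On affine plane curve evolution.
{\em J. Funct. Anal.} 119, 79--120.

\bibitem{Tso} K. Tso (1985). Deforming a hypersurface by its Gauss--Kronecker
curvature. {\em Comm. Pure Appl. Math.} 38, 867--882.

\bibitem{Wang} L. Wang (1992). On the regularity theory of fully nonlinear
parabolic equations II. {\em Comm. Pure Appl. Math.} 45, 141--178.

\end{thebibliography}

\end{document}
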